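\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
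\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\bj}{\mathbf j}
\newcommand{\bp}{\mathbf p}
\newcommand{\Div}{\operatorname{div}}

\title[Contact angle hysteresis in Diophantine directions]
{Vanishing of Contact Angle Hysteresis\\ in Diophantine Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weak periodic texture causes no contact angle hysteresis in
Diophantine directions. Consider a wall in $\R^{d+1}$ whose height and
adhesion coefficient are smooth, $\Z^d$-periodic, and within $\varepsilon$ of
constants in a fixed $C^k$ norm. Outside a set of directions of measure
$O(\varepsilon^{d-1})$, every plane-like equilibrium interface, stable or not,
has exactly the apparent angle of the Wenzel--Cassie law. In the other
directions we bound the hysteresis by an explicit arithmetic function. The same
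results hold for the Alt--Caffarelli problem, whose pinning interval therefore
collapses to a point for an open set of media. The proof constructs smooth
foliations by stationary or moving fronts, using a ground-state substitution
and Hamilton's implicit function theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ with $d\ge2$, and let $h,\beta\in C^\infty(\T^d)$. We
regard the graph of $h$ as a solid wall bounding
$\Omega=\{(x,y)\in\R^d\times\R:y>h(x)\}$, and $\beta$ as its adhesion
coefficient. On the scale of the texture, the free surface of a liquid at rest
is a minimal hypersurface meeting the wall at the angle $\arccos\beta$. From
far away it looks like a half-hyperplane, whose inclination is the
\emph{apparent} contact angle. We call a direction \emph{pinned} if it is
normal to the contact lines of two equilibria with different apparent angles.
This phenomenon is contact angle hysteresis.

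Energy minimizers select a single apparent angle
\cite{AlbertiDeSimone,CaffarelliMellet1}. For weak textures its cosine is
predicted by the laws of Wenzel \cite{Wenzel} and Cassie \cite{Cassie} to be
\begin{equation}\label{eq:betabar}
  \bar\beta=\int_{\T^d}\beta\,\sqrt{1+|\nabla h|^2}\,dx .
\end{equation}
Other equilibria need not have this angle \cite{CaffarelliMellet2}. Joanny and
de Gennes \cite{JoannyDeGennes} argued that an isolated smooth defect produces
no hysteresis if it is weak enough. Robbins and Joanny \cite{RobbinsJoanny}
argued that randomly placed weak defects nevertheless pin the contact line
collectively. This leaves the question of whether weak \emph{periodic}
heterogeneity must pin.

The rigorous theory is most developed for the Alt--Caffarelli problem
\cite{AltCaffarelli},
\begin{equation}\label{eq:AC}
  \Delta u=0\ \text{ in }\{u>0\},\qquad
  |\nabla u|=Q(x)\ \text{ on }\partial\{u>0\},
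\end{equation}
with $Q>0$ periodic, which is the small-angle model of capillarity. By work of
Caffarelli and Lee \cite{CaffarelliLee}, Kim \cite{Kim} and Feldman
\cite{Feldman}, the slopes of plane-like solutions in a direction $e$ fill an
interval $[Q_*(e),Q^*(e)]$, the \emph{pinning interval}. Feldman studied its
continuity in $e$ and gave a medium that is pinned in every direction. See
\cite{FeldmanSmart} for a lattice model, \cite{AFS} for recent work on
extremal solutions, and \cite{LFO} for the computation of the hysteresis
interval on rough walls.

In the opposite direction much less is known. A laminar medium, one that
depends on a single coordinate, is pinned only along that coordinate. One can
also manufacture a medium to fit a chosen family of solutions. We know of no
result that excludes hysteresis, even in one direction, for a prescribed medium
without such special structure. In particular, it was open whether the absence
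of hysteresis can be stable under perturbation of the medium.

In this paper we show that it is stable, in every dimension, for
\eqref{eq:AC} and for the full capillarity problem. The method comes from the
stability theory of minimal foliations on tori, due to Moser \cite{Moser1988}
in codimension one and to Nguyen \cite{Nguyen} in arbitrary codimension. We
follow the scheme of \cite{Nguyen}. One divides a variation by the Jacobi field
that relabels the leaves. The terms that survive at an exact solution stay in
the operator to be inverted, and those proportional to the residual go into the
quadratic error of Hamilton's theorem. Related substitutions appear in
\cite{SalamonZehnder} and, for long-range chains, in \cite{delaLlave}. In our
problem the operator is nonlocal, the leaves have a free boundary and an
unknown slope at infinity, and we must also treat moving fronts, which are not
variational.

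We handle both models at once. Fix a unit vector $e\in\R^d$, put $P=e^\perp$,
and write $x=x'+x_ee$ with $x'\in P$. Consider an interface
$x_e=\varphi(x',y)$, with the liquid on the side $x_e>\varphi$. For
$(p,q)\in P\times\R$, let $F$ be one of the integrands
\[
  \text{(C)}\quad F=\sqrt{1+|p|^2+q^2},
  \qquad\qquad
  \text{(B)}\quad F=\frac{1+|p|^2}{q},\quad q>0 .
\]
Let $\bj$ be the vertical unit vector and $\nu$ the upward unit normal of the
wall. Set
\begin{equation}\label{eq:HB}
\begin{gathered}
  \bn(p,q)=F_p+(p\cdot F_p+qF_q-F)\,e+F_q\,\bj,\\
  \sH[\varphi]=\Div F'(\nabla\varphi),\qquad
  \sB[\varphi]=\bn(\nabla\varphi)\cdot\nu-\beta,
\end{gathered}
\end{equation}
where $F'=(F_p,F_q)$. The equilibrium equations are $\sH=0$ in $\Omega$ and
$\sB=0$ on the wall.

In case (C), $\bn$ is the outer unit normal of the liquid and $\sB=0$ is
Young's law. In case (B) we always take $h=0$ and $\beta=-Q^2$. If the
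interface is written as $y=u(x)$, then $\sH=-2\Delta u$ and
$\sB=Q^2-|\nabla u|^2$, so we recover \eqref{eq:AC}.

The function $\sigma(a)=F_q(0,a)$ is strictly increasing. It equals the cosine
of the angle of the wedge $\{x_e>ay\}$ in case (C), and $-a^{-2}$ in case (B).
Let $\cI(e)$ be the set of values $\sigma(a)$ for which some equilibrium stays
at bounded distance from this wedge. Equilibria are not required to be stable,
smooth, or graphical; see Definition~\ref{def:equilibrium}.

From now on we fix the model, an integer $\tau\ge2$, and a reference slope
$a_0$, positive in case (B). We put $\beta_0=\sigma(a_0)$. Writing $\xi_P$ for
the projection of $\xi$ to $P$, define
\begin{equation}\label{eq:cgamma}
  c_\gamma(e)=\sup_{\xi\in\Z^d\setminus\{0\}}
  \frac{\bigl(\gamma|\xi|^{-\tau}-|\xi_P|\bigr)_+}{|\xi|}\in[0,\gamma].
\end{equation}
This number vanishes exactly when $e$ satisfies the Diophantine condition
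$|\xi_P|\ge\gamma|\xi|^{-\tau}$ for all $\xi\ne0$. Our main result is as
follows.

\begin{Th}\label{thm:main}
There are an integer $k$ and constants $\varepsilon_0,\gamma_0,C>0$ with the
following property. Suppose that $0<\gamma\le\gamma_0$ and
\begin{equation}\label{eq:small}
  \|\beta-\beta_0\|_{C^k}+\|h\|_{C^k}\le\varepsilon_0\gamma .
\end{equation}
Then, for every direction $e$,
\[
  \cI(e)\subset\bigl[\bar\beta-2c_\gamma(e),\ \bar\beta+2c_\gamma(e)\bigr].
\]
If $c_\gamma(e)=0$, then $\cI(e)=\{\bar\beta\}$. Moreover, the set
$\{c_\gamma>0\}\subset S^{d-1}$ has measure at most $C\gamma^{d-1}$, and
$\int_{S^{d-1}}c_\gamma\le C\gamma^d$.
\end{Th}

\begin{Cor}\label{cor:AC}
Let $e$ be Diophantine with some exponent. For every smooth periodic $Q$ in a
$C^k$ neighborhood of a positive constant, with $k$ depending on the exponent,
\[
  Q_*(e)=Q^*(e)=\Bigl(\int_{\T^d}Q^2\,dx\Bigr)^{1/2}.
\]
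\end{Cor}

Theorem~\ref{thm:main} rests on the construction of exact fronts. Let $V$ be
the normal velocity of the contact line within the wall, counted positive
towards the wet side. We consider the quasi-static law $\sH=0$, $V=\sB$.

\begin{Th}\label{thm:fronts}
Assume \eqref{eq:small}, and let $c_\gamma(e)\le|c|\le\gamma_0$. Then there
are a slope $a$ and a smooth $\Z^d$-invariant foliation of $\overline\Omega$
by graphs $\Sigma_s=\{x_e=\varphi_s\}$, $s\in\R$, such that
$|\varphi_s-s-ay|\le1$ and $t\mapsto\Sigma_{ct}$ solves $\sH=0$, $V=\sB$. The
slope satisfies
\begin{equation}\label{eq:mobility}
  \sigma(a)=\bar\beta+\mu c\qquad\text{for some }\mu\in[\tfrac12,2].
\end{equation}
If $c=0$, the leaves are equilibria with a common calibration, and they
minimize the energy under compactly supported perturbations.
\end{Th}

Thus, in a Diophantine direction, there are fronts of every small speed, and
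the speed is comparable to the driving force $\sigma(a)-\bar\beta$.

\begin{Rem}
Some restriction on $e$ is necessary. For $h=0$,
$\beta=\beta_0+\varepsilon\cos2\pi x_1$ and $e=e_1$, flat interfaces show that
$\cI(e_1)\supset[\beta_0-\varepsilon,\beta_0+\varepsilon]$. Since
$c_\gamma(e_1)=\gamma$, the bound in Theorem~\ref{thm:main} has the right
order there. Some smallness is also necessary, by Feldman's example. We do not
prove lower bounds for the hysteresis, and we do not decide whether it
vanishes in a given irrational direction with $c_\gamma(e)>0$.
\end{Rem}

\medskip
\noindent\textbf{Sketch of the proof.}
We describe a periodic family of contact lines by a map
$z\mapsto z+\eta(z)e$ of $\T^d$. The interior equation is solved exactly in a
Wiener algebra, where it has no small divisors. What remains is one nonlocal
equation $\cE(\eta,a)=0$ on $\T^d$. Relabelling the leaves changes $\eta$ by
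$J=1+\partial_e\eta$, and we prove that
\[
  D_\eta\cE[Jw]=w\,\partial_e\cE+\cL w .
\]
The first term on the right is linear in the residual. The operator $\cL$ sees
only derivatives of $w$ along the leaves and the drift $c\,\partial_ew$. It is
therefore a relatively bounded perturbation of a Fourier multiplier of size
$|\xi_P|+|c||\xi|$, even where that multiplier is very small. A Neumann series
inverts it, with the slope $a$ acting as a modifying term in the sense of
\cite{Moser1967}. Hamilton's theorem then gives the fronts. The divergence
theorem yields \eqref{eq:mobility}, and the fronts of speeds $\pm c_\gamma(e)$
serve as barriers for arbitrary equilibria.
\medskip

Section~\ref{sec:tame} sets up the tame spaces. In Section~\ref{sec:geometry}
we reduce the problem to the contact line, and in Section~\ref{sec:linear} we
linearize it. The approximate right inverse is built in
Section~\ref{sec:inverse}. Section~\ref{sec:proofs} contains the proofs of the
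theorems, and Appendix~\ref{app:green} proves an estimate on the half-line.

\section{Tame spaces and Hamilton's theorem}\label{sec:tame}

We use the terminology of \cite[Part II]{Hamilton}. A continuous map between
graded Fr\'echet spaces is \emph{tame} if it locally satisfies
$\|T(u)\|_l\le C_l(1+\|u\|_{l+l_0})$ for a fixed $l_0$ and all large $l$. It is
\emph{smooth tame} if it is smooth and all its derivatives are tame.
Compositions of smooth tame maps are smooth tame.

\begin{Th}[{\cite[Part III, Theorem 3.3.1]{Hamilton}}]\label{thm:hamilton}
Let $\sX,\sM,\sY$ be tame Fr\'echet spaces, let $\cO$ be an open neighborhood
of the origin in $\sX\times\sM$, and let $\cP:\cO\to\sY$ be smooth tame with
$\cP(0,0)=0$. Assume there are smooth tame maps
$\mathscr V:\cO\times\sY\to\sX$ and $\mathscr Q:\cO\times\sY\times\sY\to\sY$,
respectively linear and bilinear in the $\sY$ variables, such that
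\begin{equation}\label{eq:quadratic}
  D_u\cP\;\mathscr Vf=f+\mathscr Q\{\cP,f\}
  \qquad\text{on }\cO\times\sY,
\end{equation}
where $u$ is the $\sX$ variable. Then there is a smooth tame map $g\mapsto u(g)$,
defined near $0\in\sM$, with $u(0)=0$ and $\cP(u(g),g)=0$.
\end{Th}

We need constants that do not depend on the direction, the speed, or $\gamma$.
To obtain them we apply Theorem~\ref{thm:hamilton} once, to families. Let
$\gamma_0\le1$, to be fixed later. Let $I$ be the set of triples
$(e,c,\gamma)$ with $0<\gamma\le\gamma_0$ and $c_\gamma(e)\le|c|\le\gamma_0$.
By \eqref{eq:cgamma}, these triples satisfy
\begin{equation}\label{eq:NR}
  \Lambda(\xi):=|\xi_P|+|c||\xi|\ge\gamma|\xi|^{-\tau}
  \qquad(\xi\in\Z^d\setminus\{0\}).
\end{equation}
Until Section~\ref{sec:proofs}, every unknown is a family indexed by $I$, all
operations act index by index, and the graded norms include a supremum over
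$I$. We write $D$ for the gradient along $P$ and $\langle f\rangle$ for the
mean over $\T^d$.

For $u=\sum_\xi\hat u(\xi)e^{2\pi i\xi\cdot z}$ with coefficients in a Banach
space $\mathcal C$, put
\[
  \|u\|_\varpi=\sum_{\xi\in\Z^d}\varpi(\xi)\|\hat u(\xi)\|_{\mathcal C},
  \qquad
  \varpi(\xi)=(1+\delta|\xi|)^l,\quad 0<\delta\le1,\quad l=0,1,2,\dots
\]
The norms with $\delta=1$ are denoted by $\|u\|_l$ and define the grading. We
use four choices of $\mathcal C$:
\begin{itemize}
\item the scalars, giving the space $\cA$;
\item bounded continuous functions of $r\in[0,\infty)$, giving $\cB$;
\item continuous functions of $r$ vanishing at infinity, giving $\cB_0$;
\item integrable continuous functions of $r$ vanishing at infinity, with norm
$\|\cdot\|_{L^\infty}+\gamma\|\cdot\|_{L^1}$, giving $\cB_1$.
\end{itemize}
Every weight is submultiplicative. Hence $\cA\subset\cB$ are Banach algebras,
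and $\cB_0,\cB_1$ are modules over $\cB$, with constant $1$ in every norm
$\|\cdot\|_\varpi$.

Let $\sY$ be the space of real families in $\cA$ with all norms $\|\cdot\|_l$
finite. Splitting Fourier series into dyadic blocks exhibits $\sY$ as a tame
direct summand of a space of exponentially decreasing sequences in
$\ell^\infty(I;\ell^1)$, so $\sY$ is tame. Next put
\[
  |\eta|_l=\sup_I\ \gamma^{-1}\sum_\xi(1+|\xi|)^l\Lambda(\xi)|\hat\eta(\xi)| .
\]
Let $\sX_0$ be the space of real families of mean zero for which these norms
are finite. It is isometric to the mean-zero part of $\sY$, so it is tame. For
$\eta\in\sX_0$, \eqref{eq:NR} gives
\begin{equation}\label{eq:X}
  \|\gamma^{-1}D\eta\|_l+\|\gamma^{-1}c\,\partial_e\eta\|_l\le C|\eta|_l,
  \qquad
  \|\eta\|_l\le|\eta|_{l+\tau}.
\end{equation}
Since $\Lambda$ is subadditive, we also have, for functions of any mean,
\begin{equation}\label{eq:product}
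  |uv|_l\le C_l\bigl(|u|_l\|v\|_0+|u|_0\|v\|_l
  +\|u\|_l|v|_0+\|u\|_0|v|_l\bigr).
\end{equation}

The composition $(f,\eta)\mapsto f(z+\eta(z)e)$ is smooth tame
\cite[Part II, Theorem 2.3.3]{Hamilton}. This remains true for families.
Indeed, its derivatives are products of compositions of the same kind, and for
$\|\eta\|_{C^1}\le1$ the estimate
\[
  \|f(z+\eta e)\|_{C^l}\le C_l\bigl(\|f\|_{C^l}+\|f\|_{C^1}\|\eta\|_{C^l}\bigr)
\]
is uniform in $e$. The $C^l$ grading is tamely equivalent to ours.

The remaining nonlinear maps will be handled by one criterion. We call a map
$T$ between finite products of $\cA,\cB,\cB_0,\cB_1$ \emph{uniformly analytic}
if there are $\rho,K>0$ such that, for every index and every weight, $T$ is
holomorphic on the complex ball $\|u\|_\varpi<\rho$ and $\|T(u)\|_\varpi\le K$
there. Substitution into a convergent power series is an example. If $T$ is
uniformly analytic and $T(0)=0$, then $u\mapsto\gamma^{-1}T(\gamma u)$ is
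uniformly analytic by the Schwarz lemma. The next proof uses the familiar
device of rescaling the weight.

\begin{Lemma}\label{lem:analytic}
A uniformly analytic map is smooth tame on $\{\|u\|_0<\rho/4\}$.
\end{Lemma}

\begin{proof}
Fix $l\ge1$. From $(1+t)^l\le2+C_lt^l$ we get
$\|u\|_\varpi\le2\|u\|_0+C_l\delta^l\|u\|_l$. Given $u$ with
$\|u\|_0<\rho/4$, take $\delta^l=\min\{1,\rho/(4C_l\|u\|_l)\}$. Then
$\|u\|_\varpi\le3\rho/4$, and
\[
  \|T(u)\|_l\le\delta^{-l}\|T(u)\|_\varpi\le C_l'(1+\|u\|_l).
\]
For this $\delta$ the norms $\|\cdot\|_\varpi$ and $\|\cdot\|_l$ are
equivalent. Cauchy's estimates are uniform in the index, so $T$ is smooth near
$u$ in the norm $\|\cdot\|_l$.

For a derivative $D^jT(u)[v_1,\dots,v_j]$, choose $\delta^l$ comparable to
$(1+\|u\|_l+\sum_i\|v_i\|_l)^{-1}$, and small enough that also
$\|v_i\|_\varpi\le2\|v_i\|_0+1$. Cauchy's estimates bound the derivative in
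$\|\cdot\|_\varpi$ whenever the $\|v_i\|_0$ are bounded. Multiplying by
$\delta^{-l}$ gives the tame estimate.
\end{proof}

\section{Geometric formulation and reduction to the contact line}
\label{sec:geometry}

\subsection{Equilibria}
We use the viscosity formulation. Boundaries of subsets of $\overline\Omega$
are taken relative to $\overline\Omega$. A \emph{test graph} at a point $X$ is
a smooth local graph $x_e=\varphi(x',y)$ through $X$, with $\varphi_y>0$ in
case (B).

\begin{Def}\label{def:equilibrium}
A relatively open set $E\subset\overline\Omega$ is an \emph{equilibrium} if
the following hold for every $X\in\partial E$ and every test graph at $X$.
\begin{enumerate}
\item[(i)] If $\{x_e>\varphi\}\cap\overline\Omega\subset E$ near $X$, then
$\sH[\varphi](X)\ge0$, or $X$ is on the wall and $\sB[\varphi](X)\ge0$.
\item[(ii)] If $E\subset\{x_e>\varphi\}$ near $X$, then
$\sH[\varphi](X)\le0$, or $X$ is on the wall and $\sB[\varphi](X)\le0$.
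\end{enumerate}
It is \emph{plane-like with slope $a$} if, for some constant $C$,
\[
  \{x_e>ay+C\}\cap\overline\Omega\subset E\subset\{x_e>ay-C\}.
\]
In case (B) we require $a>0$. We let $\cI(e)$ be the set of the corresponding
values $\sigma(a)$.
\end{Def}

Classical solutions are equilibria, as one sees by comparing curvatures and
angles at a point of contact. If $u$ is a viscosity solution of \eqref{eq:AC},
then $E=\{0\le y<u(x)\}$ is an equilibrium for (B). Plane-like solutions of
slope $\alpha$ correspond to $a=1/\alpha$, so that $\sigma(a)=-\alpha^2$.

\subsection{Periodic families of graphs}
Given a function $\eta$ on $\T^d$, put
\[
  Z(z)=z+\eta(z)e,\qquad J=1+\partial_e\eta,\qquad \zeta=h\circ Z .
\]
The contact lines will be the images of the hyperplanes $P+se$ under
$z\mapsto(Z(z),\zeta(z))$. Given a slope $a$ and a function $\phi(z,r)$ on
$\T^d\times[0,\infty)$ with
\begin{equation}\label{eq:g}
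  \phi(\cdot,0)=g:=\eta-a\zeta,
\end{equation}
define
\begin{equation}\label{eq:Phi}
  \Phi(z,r)=\Bigl(z+\bigl[a(r+\zeta(z))+\phi(z,r)\bigr]e,\ r+\zeta(z)\Bigr).
\end{equation}
Then $\Sigma_s=\Phi((P+se)\times[0,\infty))$ is the graph of
\[
  \varphi_s(x',y)=s+ay+\phi\bigl(z,y-\zeta(z)\bigr),\qquad z=x'+se .
\]

For functions of $(z,r)$ we write $\nabla=(D,\partial_r)$, and $\Div$ for the
corresponding divergence. Let $S(p,q)=(p-qD\zeta,q)$. In the variables $(z,r)$,
the gradient with respect to $(x',y)$ becomes $S\nabla$ and the divergence
becomes $\Div S^T$. In particular,
\begin{equation}\label{eq:cJ}
  \nabla\varphi_s=a\bj+S\nabla\phi,\qquad
  \partial_s\varphi_s=\cJ:=1+\partial_e\phi-\phi_r\,\partial_e\zeta .
\end{equation}
The equation $\sH[\varphi_s]=0$, for all $s$, reads
\begin{equation}\label{eq:bulk}
  \Div S^T\bigl[F'(a\bj+S\nabla\phi)-F'(a\bj)\bigr]=0 .
\end{equation}
Here we subtracted a constant vector $\mathbf v$, which is allowed because
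$\Div S^T\mathbf v=0$.

\subsection{The interior problem}
In both models the Hessian $A=F''(a_0\bj)$ has the form
$\operatorname{diag}(A_1\mathrm{Id}_P,A_2)$ with $A_1,A_2>0$. Put
$\kappa(\xi)=2\pi\sqrt{A_1/A_2}\,|\xi_P|$ and
\[
  \sE g=\nabla\sum_\xi\hat g(\xi)\,e^{-\kappa(\xi)r}e^{2\pi i\xi\cdot z}.
\]
The following lemma is proved in Appendix~\ref{app:green}. It uses no
arithmetic condition.

\begin{Lemma}\label{lem:green}
Let $i\in\{0,1\}$, let $g$ be smooth, and let $\mathbf v$ be a vector field
with components in $\cB_i$. The problem
\[
  \Div(A\nabla\phi+\mathbf v)=0,\qquad \phi(\cdot,0)=g,
\]
has exactly one weak solution with $\nabla\phi\in\cB_i$. It satisfies
$\nabla\phi=\sE g+\sG\mathbf v$, where $\sG$ is linear. For every index and
every weight,
\[
  \|\sG\mathbf v\|_{\cB_i}\le C\|\mathbf v\|_{\cB_i},\quad
  \|\sE g\|_{\cB_0}\le C\|Dg\|_{\cA},\quad
  \|\sE g\|_{\cB_1}\le C\bigl(\|Dg\|_{\cA}+\gamma\|g\|_{\cA}\bigr),
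\]
with $C$ depending only on $A$ and $d$.
\end{Lemma}

\begin{Prop}\label{prop:bulk}
If $(a-a_0,D\zeta,\sE g)\in\cA\times\cA\times\cB_1$ is small, then
\eqref{eq:g} and \eqref{eq:bulk} have a unique solution with $\nabla\phi$
small in $\cB_1$. The gradient $\nabla\phi$ is a uniformly analytic function of
these data, and it vanishes when $\sE g=0$. If $\zeta$ and $g$ are smooth, then
$\phi$ is smooth, and all derivatives of $\nabla\phi$ lie in $\cB_1$.
\end{Prop}

\begin{proof}
Write $\Xi=\nabla\phi$. The field under the divergence in \eqref{eq:bulk} has
the form
\[
  \mathbf f=A\Xi+N(a,D\zeta,\Xi)\,\Xi,
\]
where $N$ is an analytic matrix function with $N(a_0,0,0)=0$. By
Lemma~\ref{lem:green}, the problem is equivalent to
\[
  \Xi=\sE g+\sG\bigl[N(a,D\zeta,\Xi)\,\Xi\bigr].
\]
For small data the right side is a contraction of a small ball in $\cB_1$.
Neither the radii nor the contraction constant depend on the index or the
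weight. The Picard iterates are holomorphic in the data and converge
uniformly, which proves the first two statements.

By Lemma~\ref{lem:analytic}, smooth data give $\|\Xi\|_l<\infty$ for all $l$.
Write $\mathbf f=(\mathbf f_p,f_q)$. Then
$\partial_rf_q=-D\cdot\mathbf f_p$ and $\partial_rD\phi=D\phi_r$ lie in $\cB_1$
with all norms finite. Since $\partial f_q/\partial\phi_r$ is close to $A_2$,
we can write $\phi_r$ as an analytic function of $(a,D\zeta,D\phi,f_q)$. Hence
$\phi_{rr}\in\cB_1$, and we continue by induction.
\end{proof}

\subsection{The residual map}
Let $\phi$ be given by Proposition~\ref{prop:bulk}, and let
$\bp=(a\bj+S\nabla\phi)|_{r=0}$ be the slope on the contact line. The contact
line of $\Sigma_{ct}$ projects to the graph $x_e=ct+\eta(x'+cte)$. In the
induced metric of the wall, its normal velocity is $cJm$, where
\[
  m=m(\nabla h\circ Z,D\eta),\qquad
  m(\mathbf h,p)=\Bigl(|e-p|^2-
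  \frac{(\mathbf h\cdot(e-p))^2}{1+|\mathbf h|^2}\Bigr)^{-1/2}.
\]
The law $V=\sB$ is therefore equivalent to the vanishing of
\begin{equation}\label{eq:E}
  \cE=\bn(\bp)\cdot(\nu\circ Z)-\beta\circ Z-cJm .
\end{equation}

Define $a_c$ by $\sigma(a_c)=\beta_0+c$, so that $|a_c-a_0|\le C\gamma_0$. We
rescale by setting
\[
  a=a_c+\gamma\lambda,\qquad
  \beta=\beta_0+\gamma\tilde\beta,\qquad
  h=\gamma\tilde h,\qquad
  \cP=\gamma^{-1}\cE .
\]
The unknown is $(\eta,\lambda)\in\sX:=\sX_0\times\ell^\infty(I)$. The parameter
$(\tilde\beta,\tilde h)$ does not depend on the index. It lies in
$\sM=C^\infty(\T^d)^2$, or in $C^\infty(\T^d)\times\{0\}$ in case (B).

\begin{Lemma}\label{lem:residual}
If $\gamma_0$ is small, then $\gamma^{-1}\nabla\phi\in\cB_1$, $\phi\in\cB$ and
$\cP\in\sY$ are smooth tame functions on a neighborhood of the origin in
$\sX\times\sM$. All three vanish at the origin.
\end{Lemma}

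\begin{proof}
Consider the list
\[
  v=\bigl(a-a_c,\ \sE g,\ D\zeta,\ D\eta,\ c\,\partial_e\eta,\
  \nabla h\circ Z,\ \beta\circ Z-\beta_0\bigr).
\]
By \eqref{eq:X}, Lemma~\ref{lem:green} and the tameness of composition,
$\gamma^{-1}v$ is smooth tame, and it vanishes at the origin.

For small $\gamma_0$, Proposition~\ref{prop:bulk} shows that $\nabla\phi$ is
uniformly analytic in $v$. So is $\cE$, because
$cJm=(c+c\,\partial_e\eta)m$. At $v=0$ we have $\nabla\phi=0$ and
$\cE=\sigma(a_c)-\beta_0-c=0$. Hence $\gamma^{-1}\nabla\phi$ and $\cP$ are
uniformly analytic in $\gamma^{-1}v$, and Lemma~\ref{lem:analytic} applies.

Finally, $\phi=g+\int_0^r\phi_r$. The integral is bounded in $\cB$ by the
$\cB_1$ norm of $\gamma^{-1}\phi_r$, in every weight.
\end{proof}

\section{Linearization and the ground-state substitution}\label{sec:linear}

By Lemma~\ref{lem:residual} and \eqref{eq:cJ}, the function $\cJ\in\cB$ is
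smooth tame and equals $1$ at the origin. Define
\[
  M=S^TF''(a\bj+S\nabla\phi)\,S,\qquad
  \mathbf b=\cJ\,S^T\,\partial_{\bp}\bigl(\bn(\bp)\cdot(\nu\circ Z)\bigr)
  \quad\text{at }r=0 .
\]
At the origin, $M=F''(a_c\bj)$ and $\mathbf b=F''(a_c\bj)\bj$. We take
$\gamma_0$ and the neighborhood of the origin so small that $\cJ-1$ and
$\cJ^2M-A$ are small in the norm $\|\cdot\|_0$ of $\cB$. By
Lemma~\ref{lem:green}, the problem
\begin{equation}\label{eq:W}
  \Div(\cJ^2M\nabla W)=0,\qquad W(\cdot,0)=w,\qquad \nabla W\in\cB_0,
\end{equation}
then has a unique solution for each smooth $w$, and
\begin{equation}\label{eq:Wseries}
  \nabla W=\bigl(1-\sG(\cJ^2M-A)\bigr)^{-1}\sE w .
\end{equation}

\begin{Lemma}\label{lem:groundstate}
For every smooth $w$ on $\T^d$,
\begin{equation}\label{eq:groundstate}
  D_\eta\cE[Jw]=w\,\partial_e\cE+\cL w,
\end{equation}
where, with $W$ given by \eqref{eq:W},
\begin{equation}\label{eq:L}
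  \cL w=\mathbf b\cdot\nabla W|_{r=0}-Jm\,c\,\partial_ew-cJ^2m_p\cdot Dw .
\end{equation}
In particular, $\cL$ annihilates constants.
\end{Lemma}

\begin{proof}
Let $\delta$ denote the derivative in the direction $\delta\eta=Jw$, with $a$
fixed. Since $\delta Z=w\,\partial_eZ$, every function $f$ on $\T^d$ satisfies
$\delta(f\circ Z)=w\,\partial_e(f\circ Z)$. This applies to $\zeta$, $\nu\circ Z$,
$\beta\circ Z$ and $\nabla h\circ Z$. By the product rule,
\begin{equation}\label{eq:deltaJ}
  \delta D\eta=w\,\partial_eD\eta+J\,Dw,\qquad
  \delta J=w\,\partial_eJ+J\,\partial_ew .
\end{equation}

It remains to compute $\delta\bp$. The variation of $\varphi_s$ at a fixed
point $(x',y)$ is
\[
  \dot\varphi=\delta\phi-\phi_r\,\delta\zeta .
\]
Both $\dot\varphi$ and $\cJ=\partial_s\varphi_s$ are derivatives of families of
solutions of $\sH=0$. Hence both solve $\Div(M\nabla\,\cdot\,)=0$. Put
$W=\dot\varphi/\cJ$. Since $M$ is symmetric,
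\[
  \Div(\cJ^2M\nabla W)
  =\Div\bigl(\cJ M\nabla\dot\varphi-\dot\varphi M\nabla\cJ\bigr)=0 .
\]
On $r=0$, \eqref{eq:g} and \eqref{eq:cJ} give
\[
  \dot\varphi=Jw-(a+\phi_r)\,w\,\partial_e\zeta=\cJ w .
\]
By Proposition~\ref{prop:bulk} and Lemma~\ref{lem:residual}, the functions
$\dot\varphi$ and $1/\cJ$ lie in $\cB$, while $\nabla\dot\varphi$ and
$\nabla\cJ$ lie in $\cB_0$. Thus $\nabla W\in\cB_0$, and $W$ is the solution of
\eqref{eq:W}.

Now $\bp$ is the value of $\nabla\varphi_s$ at height $y=\zeta$. Differentiating
it with respect to the variation and with respect to $s$, we find on $r=0$ that
\[
  \delta\bp=S\nabla\dot\varphi+(\partial_y\nabla\varphi_s)\,\delta\zeta,
  \qquad
  \partial_e\bp=S\nabla\cJ+(\partial_y\nabla\varphi_s)\,\partial_e\zeta .
\]
Inserting $\dot\varphi=\cJ W$ and $\delta\zeta=w\,\partial_e\zeta$ yields
\begin{equation}\label{eq:deltap}
  \delta\bp=w\,\partial_e\bp+\cJ\,S\nabla W|_{r=0}.
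\end{equation}
Apply the chain rule to \eqref{eq:E}. The terms that contain $w$ without
derivatives add up to $w\,\partial_e\cE$. The remaining terms in
\eqref{eq:deltaJ} and \eqref{eq:deltap} give \eqref{eq:L}.
\end{proof}

\begin{Rem}
In \cite{Nguyen}, the first-order term that survives the substitution is a
skew matrix current. That current vanishes for hypersurfaces. Here the
surviving term is the drift $Jm\,c\,\partial_ew$. It is transverse to the
leaves and is not controlled by the residual, so it must be inverted together
with the nonlocal part of $\cL$.
\end{Rem}

\section{Tame inversion and the approximate right inverse}\label{sec:inverse}

Let $\cL_0w=A_2\,\bj\cdot\sE w|_{r=0}-c\,\partial_ew$. This is the Fourier
multiplier with symbol $-A_2\kappa(\xi)-2\pi ic\,\xi\cdot e$. Since $|c|\le1$,
the modulus of the symbol is comparable to $\Lambda(\xi)$. Let
$\ell=\partial_\lambda\cP$, a smooth tame element of $\sY$ that equals
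$\sigma'(a_c)$ at the origin. Note that $\sigma'(a_0)=A_2$.

\begin{Prop}\label{prop:inverse}
If $\gamma_0$ is small, there is a neighborhood $\cO$ of the origin in
$\sX\times\sM$ on which the equation
\begin{equation}\label{eq:linear}
  \gamma^{-1}\cL w+\ell\,\dot\lambda=f,\qquad f\in\sY,
\end{equation}
has a solution $(w,\dot\lambda)\in\sX$ that is linear in $f$ and smooth tame
on $\cO\times\sY$.
\end{Prop}

\begin{proof}
We look for a solution of the form
\begin{equation}\label{eq:ansatz}
  w=\gamma\,\cL_0^{-1}(\omega-\langle\omega\rangle),\qquad
  \dot\lambda=\langle\omega\rangle/A_2 .
\end{equation}
Then $|w|_l\le C\|\omega\|_l$. More precisely, for every index and every weight,
\begin{equation}\label{eq:relative}
  \|\sE w\|_{\cB_0}+\|Dw\|_{\cA}+\|c\,\partial_ew\|_{\cA}
  \le C\gamma\|\omega\|_{\cA}.
\end{equation}
Collect the coefficients in the list
\[
  \mathbf k=\bigl(\cJ^2M-A,\ \mathbf b-A_2\bj,\ Jm-1,\ cJ^2m_p,\ \ell-A_2\bigr)
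  \in\cB\times\cA^4 .
\]
By \eqref{eq:L},
\begin{align*}
  (\cL-\cL_0)w={}&(\mathbf b-A_2\bj)\cdot\nabla W|_{r=0}
  +A_2\,\bj\cdot(\nabla W-\sE w)|_{r=0}\\
  &-(Jm-1)\,c\,\partial_ew-cJ^2m_p\cdot Dw .
\end{align*}
Together with \eqref{eq:Wseries} and \eqref{eq:relative}, this turns
\eqref{eq:linear} into
\[
  \omega+\mathcal R(\mathbf k)\,\omega=f .
\]
The operator $\mathcal R(\mathbf k)$ on $\cA$ is holomorphic in $\mathbf k$ on a
fixed ball. In every weight its norm is at most $C\|\mathbf k\|_\varpi$, with
$C$ independent of the index, the weight and $\gamma_0$. Therefore
$\omega=(1+\mathcal R(\mathbf k))^{-1}f$ is uniformly analytic in
$(\mathbf k,f)$. By Lemma~\ref{lem:analytic} and linearity in $f$, it is smooth
tame for $\|\mathbf k\|_0$ small and all $f$.

The list $\mathbf k$ is smooth tame on a neighborhood of the origin, by
Lemmas~\ref{lem:analytic} and~\ref{lem:residual}. At the origin,
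$\|\mathbf k\|_0\le C\gamma_0$. We now fix $\gamma_0$, and then $\cO$, so that
$\|\mathbf k\|_0$ is as small as required throughout $\cO$. All the operators
involved preserve real functions.
\end{proof}

\begin{Prop}\label{prop:approx}
On $\cO$, the map $\cP$ satisfies the hypotheses of
Theorem~\ref{thm:hamilton}.
\end{Prop}

\begin{proof}
Given $f$, let $(w,\dot\lambda)$ be the solution from
Proposition~\ref{prop:inverse}. Put $w_f=w-\langle Jw\rangle$, and define
\[
  \mathscr Vf=(Jw_f,\dot\lambda),\qquad
  \mathscr Q\{f',f\}=w_f\,\partial_ef' .
\]
Since $\langle J\rangle=1$, the function $Jw_f$ has mean zero. By \eqref{eq:X}
and \eqref{eq:product}, the maps $\mathscr V$ and $\mathscr Q$ are smooth tame
with values in $\sX$ and $\sY$. Since $\cL w_f=\cL w$,
Lemma~\ref{lem:groundstate} gives
\[
  D_{(\eta,\lambda)}\cP\;\mathscr Vf
  =w_f\,\partial_e\cP+\gamma^{-1}\cL w+\ell\,\dot\lambda
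  =f+\mathscr Q\{\cP,f\}.
\]
This is \eqref{eq:quadratic}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:fronts}}
By Theorem~\ref{thm:hamilton} and Proposition~\ref{prop:approx}, the equation
$\cP=0$ has a solution $(\eta,\lambda)$ for every $(\tilde\beta,\tilde h)$ in a
neighborhood of $0$ in $\sM$. The solution is continuous in the parameter and
vanishes at $0$. By Lemma~\ref{lem:residual}, we may shrink the neighborhood so
that $\eta$, $\zeta$ and $\phi$ are as small in $C^1$ as we wish, for all
indices at once. The resulting neighborhood contains a set
$\{\|\tilde\beta\|_{C^k}+\|\tilde h\|_{C^k}\le\varepsilon_0\}$. This defines
$k$ and $\varepsilon_0$.

Given $\beta,h,\gamma$ satisfying \eqref{eq:small}, take
$\tilde\beta=(\beta-\beta_0)/\gamma$ and $\tilde h=h/\gamma$, and evaluate the
solution at the index $(e,c,\gamma)$.

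\smallskip
\noindent\emph{The foliation.}
The map \eqref{eq:Phi} is the composition of
$(z,r)\mapsto(z+\phi e,r+\zeta)$ with a linear shear. The first map is a
bounded, $C^1$-small perturbation of the identity on the convex set
$\R^d\times[0,\infty)$. Hence $\Phi$ is a proper embedding. It maps $\{r=0\}$
onto the wall, because $Z$ is a diffeomorphism. So its image is
$\overline\Omega$. It also commutes with $\Z^d$. The graphs $\Sigma_s$
therefore form a smooth periodic foliation, and
$|\varphi_s-s-ay|=|\phi|\le1$. By construction,
\begin{equation}\label{eq:leaves}
  \sH[\varphi_s]=0,\qquad \sB[\varphi_s]=cJm=V .
\end{equation}

\smallskip
\noindent\emph{The slope.}
Let $\mathbf s$ be the slope field of the foliation, equal to $\nabla\varphi_s$
on $\Sigma_s$, and put $\mathbf N=\bn(\mathbf s)$. This is a smooth periodic
vector field on $\overline\Omega$. With $i$ running over the variables
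$(x',y)$, \eqref{eq:HB} gives
\[
  \Div_{x,y}\mathbf N
  =\sum_i(\partial_i+\mathbf s_i\,\partial_e)\,F'_i(\mathbf s)
  =\sH[\varphi_s]=0 .
\]
Since $\nabla\phi\in\cB_0$, we have $\mathbf N\cdot\bj\to\sigma(a)$ uniformly
as $y\to\infty$. The flux of $\mathbf N$ through one period of the wall is thus
$\sigma(a)$. By \eqref{eq:leaves}, \eqref{eq:betabar} and $\det Z'=J$,
\[
  \sigma(a)=\bar\beta+\mu c,\qquad
  \mu=\int_{\T^d}J^2m\,\sqrt{1+|\nabla h\circ Z|^2}\;dz .
\]
The integrand is close to $1$, so $\mu\in[\frac12,2]$.

\smallskip
\noindent\emph{The calibration.}
Let $c=0$, so that $\mathbf N\cdot\nu=\beta$ on the wall. We use the classical
argument for a field of extremals. Let $E$ be the wet side of a leaf, and let
$E'$ differ from $E$ in a bounded set. All integrals below are restricted to a
large ball. By the divergence theorem, the quantity
\[
  \int_{\partial^*E'\cap\Omega}\mathbf N\cdot n_{E'}
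  -\int_{\partial\Omega}\beta\,\chi_{E'}
\]
is the same for $E'$ as for $E$, where $n_{E'}$ is the outer normal.

In case (C), let $E'$ have locally finite perimeter. Since $|\mathbf N|=1$, the
first integral is at most the perimeter of $E'$ in $\Omega$, with equality for
$E$. So $E$ minimizes the capillary energy.

In case (B), let $E'=\{0\le y<v(x)\}$ with $v\ge0$ Lipschitz. If the leaf
through a point is $y=u(x)$, then $\mathbf N=(-2\nabla u,-|\nabla u|^2)$ there.
The flux through the graph of $v$ has density
$2\nabla u\cdot\nabla v-|\nabla u|^2\le|\nabla v|^2$, with equality on a leaf.
So the leaves minimize $\int|\nabla v|^2+Q^2\chi_{\{v>0\}}$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
We first compare an arbitrary equilibrium with the fronts.

\begin{Lemma}\label{lem:barrier}
Let $a$ be the slope of the foliation of speed $c$ constructed above, and let
$E$ be a plane-like equilibrium in the same direction with slope $a'$. If
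$c\le0$, then $a'\ge a$. If $c\ge0$, then $a'\le a$.
\end{Lemma}

\begin{proof}
Suppose that $c\le0$ and $a'<a$. Through $\Phi$, we use $(x',s,r)$ as
coordinates on $\overline\Omega$, where $z=x'+se$. We have $x_e=s+ay+O(1)$ and
$y=r+O(1)$. Hence, for some $C_1$,
\[
  s\le C_1-(a-a')r\qquad\text{on the closed set }\overline\Omega\setminus E .
\]
Fix $X_0\in\overline\Omega\setminus E$, and choose $R>0$ with
$C_1+1-\frac12(a-a')R<s(X_0)-1$. Let $\psi$ be a smooth increasing function
with bounded derivative such that $\psi(r)=e^{Kr}$ on $[0,R+1]$. The constant
$K$ is chosen below. For $\delta>0$ put
\[
  f=s+\delta\psi(r)-\delta^2\sqrt{1+|x'|^2}.
\]

For small $\delta$ we have $f(X_0)\ge s(X_0)-1$ and
$\delta\psi(r)\le1+\frac12(a-a')r$. It follows that the maximum of $f$ over
$\overline\Omega\setminus E$ is attained at a point $X_*$ with $r\le R$. The
set $\{f>f(X_*)\}$ lies in $E$. Since $f$ increases with $s$, we have
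$X_*\in\partial E$. Near $X_*$ the level set of $f$ is a test graph
$x_e=\varphi$, to which Definition~\ref{def:equilibrium}(i) applies.

We compare $\varphi$ with the leaf $\varphi_s$ through $X_*$. The gradient of
$r$ along that leaf is $S\bj$, and $\partial_s\varphi_s=\cJ$. Implicit
differentiation gives, at $X_*$,
\begin{align*}
  \nabla\varphi&=\nabla\varphi_s-\delta\,\cJ\,\psi'\,S\bj+O(\delta^2),\\
  \nabla^2\varphi&=\nabla^2\varphi_s
  -\delta\bigl(\cJ\,\psi''\,S\bj\otimes S\bj+O(\psi')\bigr)+O(\delta^2).
\end{align*}
All coefficients are smooth on the compact set $\T^d\times[0,R]$. The error
terms are therefore uniform in $X_*$, and the constant in $O(\psi')$ does not
depend on $K$. By \eqref{eq:leaves},
\[
  \sH[\varphi](X_*)
  =-\delta\bigl(\cJ\,(\bj\cdot M\bj)\,\psi''+O(\psi')\bigr)+O(\delta^2).
\]
If $X_*$ is on the wall, then also
\[
  \sB[\varphi](X_*)=cJm-\delta\,\psi'(0)\,\mathbf b\cdot\bj+O(\delta^2).
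\]
The coefficients $\cJ\,(\bj\cdot M\bj)$ and $\mathbf b\cdot\bj$ are close to
$A_2>0$, and $\psi''=K\psi'$ on $[0,R]$. Choose $K$ large and then $\delta$
small. Both expressions are then negative, which contradicts (i).

If $c\ge0$ and $a'>a$, then $s\ge-C_1+(a'-a)r$ on $\overline E$. We minimize
$s-\delta\psi(r)+\delta^2\sqrt{1+|x'|^2}$ over $\overline E$. The same
computation, with the signs of the perturbation reversed, contradicts (ii).
\end{proof}

Apply Theorem~\ref{thm:fronts} with $c=c_\gamma(e)$ and with $c=-c_\gamma(e)$.
Lemma~\ref{lem:barrier}, \eqref{eq:mobility} and the monotonicity of $\sigma$
show that every plane-like equilibrium satisfies
\[
  |\sigma(a')-\bar\beta|\le2c_\gamma(e).
\]
If $c_\gamma(e)=0$, the leaves of the stationary foliation are equilibria with
$\sigma(a)=\bar\beta$. Hence $\cI(e)=\{\bar\beta\}$.

It remains to estimate the exceptional set. The quotient $|\xi_P|/|\xi|$ is the
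sine of the angle between $\xi$ and $e$. So the $\xi$-th term in
\eqref{eq:cgamma} is supported in two spherical caps of total measure at most
$C(\gamma|\xi|^{-\tau-1})^{d-1}$. On these caps it is at most
$\gamma|\xi|^{-\tau-1}$. Since $(\tau+1)(d-1)>d$, we can sum over $\xi$. This
gives $|\{c_\gamma>0\}|\le C\gamma^{d-1}$ and $\int c_\gamma\le C\gamma^d$.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:AC}]
Choose $\tau\ge2$ and $\gamma\le\gamma_0$ so that $c_\gamma(e)=0$. Apply
Theorem~\ref{thm:main} in case (B), where $\bar\beta=-\int Q^2$. Every slope
$\alpha$ of a plane-like solution of \eqref{eq:AC} satisfies
$-\alpha^2\in\cI(e)=\{\bar\beta\}$.
\end{proof}

\appendix
\section{Proof of the half-line estimate}\label{app:green}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
We work with one Fourier mode and drop the hats. Write
$\mathbf v=(\mathbf v_p,v_q)$ and $\kappa=\kappa(\xi)$. The problem is
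\[
  A_2(\phi''-\kappa^2\phi)+2\pi i\,\xi_P\cdot\mathbf v_p+v_q'=0,
  \qquad \phi(0)=g .
\]
If $\kappa=0$, then $A_2\phi'+v_q$ is constant and tends to $0$ at infinity.
Hence $\nabla\phi=(0,-v_q/A_2)$, and all the claims follow.

Let $\kappa>0$. The solution is unique, because the gradient of
$\sinh\kappa r$ does not decay. With the Dirichlet Green function
\[
  G(r,r')=\frac{e^{-\kappa|r-r'|}-e^{-\kappa(r+r')}}{2\kappa},
\]
it is given by
\[
  \phi(r)=ge^{-\kappa r}+\frac1{A_2}\int_0^\infty
  \bigl(2\pi i\,G\,\xi_P\cdot\mathbf v_p-\partial_{r'}G\,v_q\bigr)\,dr' .
\]
The gradient of the first term is bounded by $C\kappa|g|e^{-\kappa r}$. Its
supremum is at most $C\kappa|g|$ and its integral is at most $C|g|$. This gives
the two bounds for $\sE$.

The gradient of the second term is $(0,-v_q/A_2)$ plus an integral operator
applied to $\mathbf v$. The kernel of that operator is bounded by
$C\kappa e^{-\kappa|r-r'|}$. By Young's inequality it acts on $L^1$ and on
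$L^\infty$ with norm independent of $\kappa$. It also preserves continuous
functions vanishing at infinity. Multiplying these bounds by $\varpi(\xi)$ and
summing over $\xi$ completes the proof.
\end{proof}

\end{document}
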